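\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}\newcommand{\HH}{\mathcal H}
\newcommand{\B}{\mathcal B}\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathcal E}\newcommand{\NN}{\mathcal N}
\newcommand{\s}{\sigma}\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Gibbs measure for the KP-I equation]
{The Gibbs measure for the KP-I equation and its sharp phase transition}
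\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Gibbs measure for the KP-I equation on the two-dimensional torus, with a cutoff $K$ on the Wick-ordered mass, and determine its complete phase diagram. The renormalized partition function converges if the coupling constant satisfies $\s^2<12$ and diverges if $\s^2>12$. At $\s^2=12$ a second transition occurs: convergence holds exactly when $K\le K_0$, for an explicit $K_0$. The limiting measure is singular with respect to the Gaussian measure, and it is the law at each time of a stationary global weak solution. The critical case rests on a finite-volume correction to the action of the lump soliton and on a covering argument for the Gaussian fluctuations around it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
In this paper, we study the statistical mechanics of the Kadomtsev--Petviashvili I equation
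\begin{equation}\label{KP}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\s\,\partial_x(u^2)=0
\end{equation}
on $\T^2=(\R/2\pi\Z)^2$. Here $u$ is real and has mean zero in $x$, and $\s\in\R\setminus\{0\}$ is the coupling constant. The flow conserves the mass $\int u^2$ and the Hamiltonian
\[
H(u)=\frac12\int_{\T^2}(\partial_xu)^2+(\partial_x^{-1}\partial_yu)^2-\frac\s3\int_{\T^2}u^3 .
\]
Since $H$ is unbounded from below, we follow Lebowitz--Rose--Speer \cite{LRS} and cut off the mass. The Gibbs measure is then formally
\begin{equation}\label{Gibbs}
d\rho(u)=Z^{-1}\ind_{\{\int:u^2:\,\le K\}}\,e^{-H(u)}\,du,\qquad K\in\R .
\end{equation}

For KdV, the $y$-independent case of \eqref{KP}, Bourgain \cite{B94} constructed the Gibbs measure and proved its invariance. To our knowledge, \eqref{Gibbs} has not been constructed for any $\s\ne0$. The obstacle is the anisotropy. In $H$, one $y$-derivative counts as two $x$-derivatives, so the model has effective dimension three and is as singular as the $\Phi^3_3$ model. The closest earlier work is thus that of Oh--Okamoto--Tolomeo \cite{OOT}, who proved that the $\Phi^3_3$ measure is normalizable for $|\s|\ll1$ and is not for $|\s|\gg1$. Nikov \cite{Nik} extended this to fractional models. These works do not locate the transition. For KP-I we locate it and also decide what happens at the transition.

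We first give a meaning to \eqref{Gibbs}. For $n=(k,l)\in\Z^2$ with $k\ne0$, let
\[
\omega(n)=k^2+l^2/k^2,\qquad \jb n=(k^4+l^2)^{1/4}.
\]
Let $\mu$ be the law of $u(z)=\frac1{2\pi}\sum_{k\ne0}u_ne^{in\cdot z}$, $z=(x,y)$, where $u_{-n}=\overline{u_n}$ and the variables $\omega(n)^{1/2}u_n$, $k>0$, are independent standard complex Gaussians. List the frequencies with $k>0$ as $n_1=(1,0),n_2,\dots$, with $\jb{n_j}$ nondecreasing. Let $P_N$ be the projection onto the frequencies $\pm n_1,\dots,\pm n_N$, and set
\[
V_N=\frac\s3\int_{\T^2}(P_Nu)^3,\qquad M_N=\|P_Nu\|_{L^2}^2-\E_\mu\|P_Nu\|_{L^2}^2,\qquad \alpha_N=\frac12\E_\mu V_N^2 .
\]
The cubic term is already Wick-ordered, since $\int u=0$. The constant $\alpha_N\sim\log N$ is the usual second-order counterterm. We define
\[
d\nu_N^K=\ind_{\{M_N\le K\}}e^{V_N-\alpha_N}d\mu,\qquad Z_N=\nu_N^K(1),\qquad \rho_N=Z_N^{-1}\nu_N^K ,
\]
the last for $N$ so large that $Z_N>0$. Finally, $\HH^s$ denotes the space with norm $\|u\|_{\HH^s}^2=\sum_{k\ne0}\jb n^{2s}|u_n|^2$.

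\begin{theorem}\label{THM:1}
Let $\s\in\R\setminus\{0\}$ and $K\in\R$, and set
\begin{equation}\label{K0}
K_0=\pi-4\pi\sum_{k=1}^\infty\frac1{e^{2\pi k^2}-1}=3.118\ldots
\end{equation}
\begin{itemize}
\item[(i)] \textup{(Supercritical case)} If $\s^2>12$, then $Z_N\to\infty$.
\item[(ii)] \textup{(Subcritical case)} If $\s^2<12$, then $Z_N\to Z\in(0,\infty)$. The measures $\rho_N$ converge weakly on $\HH^{-s}$, for every $s>\frac12$, to a probability measure $\rho$ which is singular with respect to $\mu$.
\item[(iii)] \textup{(Critical case)} Let $\s^2=12$. If $K>K_0$, then $Z_N\to\infty$. If $K\le K_0$, then all the conclusions of \textup{(ii)} hold.
\end{itemize}
\end{theorem}

We call $(\s,K)$ \emph{admissible} if $\s^2<12$, or if $\s^2=12$ and $K\le K_0$. In this whole range, $\rho$ is invariant in the following sense.

\begin{theorem}\label{THM:2}
Let $(\s,K)$ be admissible and $s>\frac12$. The limit $\partial_x(u^2):=\lim_{L\to\infty}\partial_x((P_Lu)^2)$ exists in $L^2(\rho;\HH^{-3})$. There is a stationary process $u$, with paths in $C(\R;\HH^{-s})$ and with law $\rho$ at each time, which almost surely solves \eqref{KP} in the sense of distributions.
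\end{theorem}

The thresholds have a simple heuristic origin. On $\R^2$, equation \eqref{KP} has the lump solitons $\s^{-1}Q_m$, where
\begin{equation}\label{lump}
Q=6\,\partial_x^2\log(3+x^2+y^2),\qquad Q_m(x,y)=m^2Q(mx,m^2y),\quad m>0 .
\end{equation}
A lump with $m\gg1$ has mass of order $m$. It can nevertheless pass the cutoff if the rest of the field is unusually small, so that its Wick-ordered mass is negative. This compensation is the mechanism of non-normalizability in \cite{OOT1,OOT}. Its cheapest form replaces $\omega$ by $\omega+m^2$ in the covariance. To leading orders, the logarithm of the weight of such configurations is
\[
\underbrace{\frac{2\pi}3m^3+\frac{K-K_0}2m^2+\frac\pi6m}_{\text{Gaussian fluctuations}}
\;-\;\underbrace{\frac{8\pi}{\s^2}\Big(m^3+\frac32m\Big)}_{\text{action of the lump on }\T^2}.
\]
The cubic terms cancel at $\s^2=12$, and the quadratic term vanishes at $K=K_0$. At that last point, the repulsion between the lump and its periodic images wins. Proving this requires an error $o(m)$ in quantities of size $m^3$. The argument has five steps.

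\begin{itemize}
\item[(i)] (\textbf{Finite-volume correction}): Proposition \ref{PROP:GN} shows that the optimal Sobolev constant on $\T^2$ is smaller than the one on $\R^2$, by a relative amount at least of order $m^{-2}$.
\item[(ii)] (\textbf{Gaussian determinant}): Lemma \ref{LEM:det} computes the effect of changing $\omega$ into $\omega+m^2$.
\item[(iii)] (\textbf{Ultraviolet stability}): Each new Fourier mode enters $V_N$ linearly. This gives an exact exponential martingale, with which Proposition \ref{PROP:comp} compares different truncations.
\item[(iv)] (\textbf{Divergence}): In Section \ref{SEC:super}, we shift the modified Gaussian measure by a lump.
\item[(v)] (\textbf{Coarse graining}): Gaussian isoperimetry alone gives the matching upper bound only up to an error of about $m^{3/2}$. Lemma \ref{LEM:tail} reduces the error to $m^{9/10}$ by covering the approximate solitons with few small balls.
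\end{itemize}

\subsection{Remarks on the main results}

\begin{remark}
Replacing $H$ by $\beta H$ amounts to replacing $(\s,K)$ by $(\beta^{-1/2}\s,\beta K)$. Hence the critical inverse temperature of \eqref{KP} is $\s^2/12$.
\end{remark}

\begin{remark}
The solutions in Theorem \ref{THM:2} are distributions, much rougher than those of the well-posedness theory near the energy space \cite{Zh,GWP}. We obtain them by the compactness method of Albeverio--Cruzeiro \cite{AC} and Burq--Thomann--Tzvetkov \cite{BTT}. We do not prove that they are unique.
\end{remark}

\begin{remark}
We use the theorem of Liu--Wei--Yang \cite{LWY} that the lump is the ground state of KP-I. The technique of finding a threshold from an optimal Gagliardo--Nirenberg constant and a shift by concentrating solitons appears in \cite{LRS,OST} and, for a cubic interaction, in \cite{BSS}. Step (iii) is a discrete relative of the Girsanov construction of Barashkov--Gubinelli \cite{BG}, combined with Nelson's argument \cite{Nel}. Step (v) refines Borell's isoperimetric approach to Gaussian chaos (see \cite{Led}). Covering the set of gradients is an idea from nonlinear large deviations \cite{CD,Eld}.
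\end{remark}

\section{Notations and function spaces}

\subsection{Notations}
The symbols $\les$ and $\sim$ denote one-sided and two-sided bounds up to constants. These constants may depend on $\s$ and $K$, but not on $m,N,L,j$. We write $\E=\E_\mu$ unless another Gaussian vector is specified, and $\F_j$ is the $\s$-algebra generated by $P_ju$. Fourier coefficients are $f_n=\frac1{2\pi}\int_{\T^2}fe^{-in\cdot z}$. Let
\[
c_m(n)=(\omega(n)+m^2)^{-1}\ \text{ if }k\ne0,\qquad c_m(0,l)=0,\qquad \Omega_k=|k|\sqrt{k^2+m^2}.
\]
The function $\jb\cdot$ satisfies the triangle inequality. Also $\omega(n)\ge\jb n^2$ and $\jb{n_j}\sim j^{1/3}$. Dyadic summation gives, for $m\ge1$, $k\neq0$, and any finite $S\subset\Z^2$,
\begin{equation}\label{sums}
\sum_{a\in S}c_0(a)\les|S|^{1/3},\quad \sum_ac_0(a)c_0(n-a)\les\frac1{\jb n},\quad \sum_ac_m(a)^2\les\frac1m,\quad \sum_a(c_0-c_m)(a)\sim m.
\end{equation}
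Lower bounds for such sums, including $\alpha_N\ges\log N$ for large $N$, come from the boxes $\{R\le k<2R,\ |l|\le R^2\}$. Each contains $\sim R^3$ points, on which $\omega\sim R^2$.

\subsection{Function spaces}
On $\T^2$ and on $\R^2$, define
\[
\|h\|_m^2=\int|\partial_xh|^2+|\partial_x^{-1}\partial_yh|^2+m^2|h|^2,
\]
with inner product $\jb{\cdot,\cdot}_m$. On $\T^2$ this norm is applied only to functions with mean zero in $x$. For $m\ge1$ and $2\le q<6$, the Hausdorff--Young and H\"older inequalities give the compact embedding
\begin{equation}\label{Sob}
\|h\|_{L^q(\T^2)}\les m^{\frac12-\frac3q}\|h\|_m .
\end{equation}
If $h$ has frequencies $\jb n>R\ge m$ only, the factor improves to $R^{\frac12-\frac3q}$. Let $\Gamma_m\in L^2(\T^2)$ and $G_m\in L^2(\R^2)$ be the convolution kernels of the multipliers $c_m$ and $(\omega+m^2)^{-1}$. By duality,
\begin{equation}\label{dual}
\|\Gamma_m*f\|_m\les m^{-1/2}\|f\|_{L^{3/2}}.
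\end{equation}

\subsection{Gaussian measures}
Let $\mu_{m,N}$ be the standard Gaussian measure on the range of $P_N$, equipped with the norm $\|\cdot\|_m$. On $\F_N$,
\begin{equation}\label{tilt}
d\mu=D_N(m)\,e^{m^2M_N/2}\,d\mu_{m,N},\qquad D_N(m)=\E\,e^{-m^2M_N/2}.
\end{equation}
If $g$ has law $\mu_{m,N}$ and $\int h=0$, then Wick's theorem and \eqref{sums} give
\begin{equation}\label{Wick}
\E\Big(\int g^3\Big)^2+\E\|P_N\Gamma_m*g^2\|_m^2\les\log(2N),\qquad
\E\Big(\int hg^2\Big)^2\les m^{-1}\|h\|_{L^2}^2 .
\end{equation}
By hypercontractivity, every polynomial $F$ of degree at most four satisfies
\begin{equation}\label{hyp}
\mu\big(|F|>\lambda\|F\|_{L^2(\mu)}\big)\le Ce^{-c\sqrt\lambda}.
\end{equation}

\section{Critical parameters}

\subsection{Optimal Sobolev inequality on the plane}
De Bouard and Saut \cite{dBS} proved that $\int h^3/\|h\|_1^3$ attains its maximum on $\R^2$. A multiple of any maximizer is a ground state, that is, a nonzero solution of least action, of
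\[
(-\partial_x^2+\partial_x^{-2}\partial_y^2+1)h=h^2 .
\]
Liu, Wei and Yang \cite{LWY} proved that every ground state is a translate of the lump $Q$ in \eqref{lump}. The three terms in $\|Q\|_1^2$ equal $16\pi$, $8\pi$ and $24\pi$. This follows from Plancherel's theorem and $\Delta\log(3+|z|^2)=12(3+|z|^2)^{-2}$. Hence $\int Q^3=\|Q\|_1^2=48\pi$, and scaling gives the following.

\begin{lemma}\label{LEM:plane}
For all $m>0$ and all real $h$ on $\R^2$, we have $\big|\int h^3\big|\le(48\pi m^3)^{-1/2}\|h\|_m^3$, with equality for $h=Q_m$.
\end{lemma}

\subsection{Optimal Sobolev inequality on the torus}

\begin{proposition}\label{PROP:GN}
For all sufficiently large $m$ and all real $h$ on $\T^2$,
\[
\Big|\int_{\T^2}h^3\Big|\le\big(48\pi(m^3+m)\big)^{-1/2}\|h\|_m^3 .
\]
\end{proposition}

The proof needs a comparison of the two kernels. The decay of $G_m$ is known (see \cite{Gra}), but we prove the form we use. Set $d(z)=|x|+m|y|$.

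\begin{lemma}\label{LEM:ker}
For $m\ge1$ and $y\ne0$, we have
\begin{align}
|G_m(z)|&\les m^{-1}d(z)^{-2}&&\text{if }d(z)\ge1,\label{k1}\\
|\Gamma_m(z)-G_m(z)|&\les m^{-1}(1+d(z))^{-2}&&\text{if }|x|,|y|\le3\pi/2,\label{k2}\\
\Gamma_m(z)-G_m(z)&=-\frac{1+O(m^{-1/4})}{24\pi m}&&\text{if }d(z)\le2m^{-1/4}.\label{k3}
\end{align}
\end{lemma}

\begin{proof}
Integrating out the second frequency gives
\[
G_m(z)=\frac m{2\pi}\int_0^\infty\cos(mxs)\Phi(s)\,ds,\qquad \Phi=\phi\,e^{-Y\psi},
\]
where $Y=m^2|y|$, $\phi=s/\sqrt{1+s^2}$ and $\psi=s\sqrt{1+s^2}$. Since $\Phi\le se^{-Ys}$, we get $|G_m|\les m^{-1}(my)^{-2}$.

The functions $\phi,\phi',\phi'',\psi'',\psi'''$ and $\phi'\psi'$ are bounded. Moreover $\psi'\ge1$ and $\phi\,(\psi')^2\les\psi$. Hence
\[
|\Phi'''|\les|\phi'''|+(1+Y)(1+Y\psi)\,Y\psi'e^{-Y\psi},\qquad\text{so}\quad\int_0^\infty|\Phi'''|\les1+Y .
\]
As $\Phi(0)=0$ and $\Phi'(0)=1$, three integrations by parts yield
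\begin{equation}\label{k4}
G_m(z)=-\frac1{2\pi mx^2}\Big(1+O\Big(\frac{m^{-1}+m|y|}{|x|}\Big)\Big).
\end{equation}
Using the first bound when $m|y|\ge|x|$ and \eqref{k4} otherwise, we obtain \eqref{k1}.

By Poisson summation, $\Gamma_m(x,y)=\sum_j\widetilde G_m(x,y+2\pi j)$, where
\[
\widetilde G_m(x,y):=\sum_{j\in\Z}G_m(x+2\pi j,y)=\frac1{2\pi}\sum_{k\ge1}\frac{k^2}{\Omega_k}e^{-\Omega_k|y|}\cos kx .
\]
The last sum is $O(m^{-1}e^{-m|y|})$ when $m|y|\ge1$. In particular, $\Gamma_m=\widetilde G_m+O(e^{-m})$ for $|y|\le3\pi/2$. Together with \eqref{k1}, this gives \eqref{k2} when $m|y|\ge1$. When $m|y|\le1$, we apply \eqref{k1} to each term of $\widetilde G_m-G_m=\sum_{j\ne0}G_m(x+2\pi j,y)$. Applying \eqref{k4} instead and using $\sum_{j\ne0}(2\pi j)^{-2}=\frac1{12}$, we obtain \eqref{k3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:GN}]
Write $J(v)=\int v^3/\|v\|_m^3$. By \eqref{Sob}, $J$ has a maximizer $h$ on $\T^2$ with $\|h\|_m=1$, and $\kappa:=J(h)\les m^{-3/2}$. Suppose that
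\begin{equation}\label{contra}
\kappa^{-2}<48\pi(m^3+m)
\end{equation}
along a sequence $m\to\infty$. Then $\kappa\sim m^{-3/2}$. The first and second variations give
\begin{equation}\label{EL}
\kappa h=\Gamma_m*h^2,\qquad 2\int h|v|^2\le\kappa\big(\|v\|_m^2+|\jb{h,v}_m|^2\big).
\end{equation}
The inequality holds for complex $v$ too, by adding the real and imaginary parts.

\smallskip\noindent\textbf{Step 1: Localization.}
Let $\eta=m^{-2}\log m$. Since $|(h^2)_n|\le\|h\|_{L^2}^2\le m^{-2}$, \eqref{EL} gives $|h_n|\les m^{-1/2}c_m(n)$. Since $\sum_lc_m(k,l)\les k^2/\Omega_k$, it follows that
\begin{equation}\label{low}
\sum_{k\neq0,\,l}k^{-2}(\omega(n)+m^2)|h_n|^2\les m^{-1}\sum_{k\ge1}\Omega_k^{-1}\les\eta .
\end{equation}
Write $h=h'+h''$, where $h''$ consists of the modes with $|k|=1$. Then $\|h''\|_m^2\les\eta$. The function $v=e^{ix}h'$ has mean zero in $x$, and
\[
\int h|v|^2=\kappa-2\kappa\|h''\|_m^2+\int h(h'')^2=\kappa(1+O(\eta)).
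\]
For $|k|\ge2$, the second difference of $\omega$ in $k$ is $O(k^{-2}\omega)$. Since $|h_{-n}|=|h_n|$, \eqref{low} gives $\|v\|_m^2\le1+C\eta$. Thus $|\jb{h,v}_m|\ge1-C\eta$ by \eqref{EL}. We translate $h$ in $x$ so that $\jb{h,v}_m>0$, and obtain $\|e^{ix}h'-h\|_m^2\les\eta$.

Next take $v=e^{iy}h$. Then $\int h|v|^2=\kappa$ and $\|v\|_m^2=1+\sum k^{-2}|h_n|^2\le1+Cm^{-2}\eta$. After a translation in $y$, the same argument gives $\|e^{iy}h-h\|_m^2\les m^{-2}\eta$. We now identify $\T^2$ with $S=[-\pi,\pi]^2$. By \eqref{Sob},
\begin{equation}\label{loc}
\|d\cdot h\|_{L^2(S)}^2\les m^{-2}\eta,\qquad \|d\cdot h\|_{L^3(S)}^2\les m^{-1}\eta .
\end{equation}

\smallskip\noindent\textbf{Step 2: Truncation of the source.}
Let $f=\kappa^{-1}h^2\ind_{\{d\le m^{-1/4}\}}\ge0$ and $h_1=\Gamma_m*f$. Since $m^{1/2}\eta\les m^{-4/3}$, \eqref{loc} gives $\|h^2-\kappa f\|_{L^{3/2}}\les m^{-7/3}$. By \eqref{dual}, \eqref{Sob} and \eqref{loc},
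\begin{equation}\label{h1}
\|h-h_1\|_m\les m^{-4/3},\qquad\|h_1^2-\kappa f\|_{L^{3/2}}\les m^{-7/3},\qquad\kappa\int f=\|h\|_{L^2}^2+o(m^{-2}).
\end{equation}
In particular, $\int f\les m^{-1/2}$. Since $J'(h)=0$ and $J''=O(\kappa)$ near $h$, we have $J(h_1)=\kappa(1+O(m^{-8/3}))$.

\smallskip\noindent\textbf{Step 3: Transfer to the plane.}
Extend $f$ by zero to $\R^2$. Let $h_2=G_m*f$ and $w=\ind_Sh_1-h_2$. By \eqref{k1} and \eqref{k2}, $|w|\les m^{-3/2}(1+d)^{-2}$ on $\R^2$. Hence $\|w\|_{L^2}\les m^{-2}$ and $\|w\|_{L^3}\les m^{-11/6}$. By \eqref{k3},
\[
I:=-\int fw=\frac{1+o(1)}{24\pi m}\Big(\int f\Big)^2=O(m^{-2}).
\]
We have $\|h_2\|_m^2=\int fh_2=\|h_1\|_m^2+I$. Expanding the cube and using \eqref{h1}, we also have
\[
\int_{\R^2}h_2^3=\int_Sh_1^3+3\kappa I+O(\kappa m^{-8/3}).
\]
Therefore
\begin{equation}\label{J2}
J(h_2)=\kappa\big(1+\tfrac32I+o(m^{-2})\big).
\end{equation}

\smallskip\noindent\textbf{Step 4: Conclusion.}
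Lemma \ref{LEM:plane}, \eqref{J2} and \eqref{contra} show that $48\pi m^3\kappa^2\to1$. Let $\vartheta=m^2\|h_2\|_{L^2}^2/\|h_2\|_m^2$. Lemma \ref{LEM:plane} with $\lambda m$ in place of $m$ gives
\[
1-o(1)\le\inf_{\lambda>0}\big(\lambda^{-1}(1-\vartheta)+\lambda\vartheta\big)=2\sqrt{\vartheta(1-\vartheta)} .
\]
So $\vartheta\to\frac12$, and hence $m^2\|h\|_{L^2}^2\to\frac12$. By \eqref{h1}, $m(\int f)^2\to12\pi$, so $m^2I\to\frac12$. Now \eqref{J2} and Lemma \ref{LEM:plane} give $\kappa^{-2}\ge48\pi(m^3+\frac32m-o(m))$. This contradicts \eqref{contra}.
\end{proof}

\subsection{The Gaussian determinant}
By independence,
\[
\log D_N(m)=\sum_{j\le N}\Big[\frac{m^2}{\omega(n_j)}-\log\Big(1+\frac{m^2}{\omega(n_j)}\Big)\Big].
\]
This increases to a limit, which we denote by $\log D(m)$.

\begin{lemma}\label{LEM:det}
Let $m\ge1$, $N\ge1$ and $b>0$. Then $\log D(m)-\log D_N(m)\les m^4N^{-1/3}$, and
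\begin{gather}
\log D(m)=\frac{2\pi}3m^3-\frac{K_0}2m^2+\frac\pi6m+O(1),\label{det}\\
\log D_N(m)+b\,m^2N^{-1/8}\le\log D(m)+C_b\,m^{4/5}.\label{slack}
\end{gather}
\end{lemma}

\begin{proof}
For fixed $k\ge1$, we have
\[
\sum_l\frac1{\omega(k,l)}=\pi\coth(\pi k^2),\qquad\prod_l\Big(1+\frac{m^2}{\omega(k,l)}\Big)=\frac{\sinh^2(\pi\Omega_k)}{\sinh^2(\pi k^2)} .
\]
With $\varphi(s)=\frac12(\sqrt{1+s^2}-s)^2$, it follows that
\[
\log D(m)=2\pi m^2\sum_{k\ge1}\varphi(k/m)+2\pi m^2\sum_{k\ge1}\frac1{e^{2\pi k^2}-1}+O(1).
\]
Here $\int_0^\infty\varphi=\frac13$, $\varphi(0)=\frac12$, $\varphi'(0)=-1$ and $\varphi'''\in L^1$. By the Euler--Maclaurin formula, the first sum is $\frac m3-\frac14+\frac1{12m}+O(m^{-2})$. This proves \eqref{det}.

The terms with $j>N$ sum to at most $\sum_{j>N}m^4\jb{n_j}^{-4}\les m^4N^{-1/3}$. By using one box with $R=C(N^{1/3}+m)$, we see that they sum to at least $cm^4/(N^{1/3}+m)$. This lower bound exceeds $bm^2N^{-1/8}$ unless $m^2\les_bN^{5/24}$. In that case $m^2N^{-1/8}\les_bm^{4/5}$. This proves \eqref{slack}.
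\end{proof}

\section{Martingale formalism for the Gibbs measure}

In this section, $\s$ and $K$ are arbitrary. Let $w_j=(P_j-P_{j-1})u$, with $P_0=0$. The frequencies $0,\pm2n_j$ of $w_j^2$ do not occur in $P_ju$, since $\jb{2n_j}>\jb{n_j}$. Hence
\[
V_j-V_{j-1}=\s\int(P_{j-1}u)^2w_j=2\s\operatorname{Re}\big(\overline{b_j}\,u_{n_j}\big),\qquad b_j=\big((P_{j-1}u)^2\big)_{n_j}.
\]
Given $\F_{j-1}$, this increment is a centered Gaussian with variance $2\s^2c_0(n_j)|b_j|^2$. Define the $\F_{N-1}$-measurable, centered random variable
\[
A_N=\s^2\sum_{j\le N}c_0(n_j)|b_j|^2-\alpha_N .
\]
For every $\lambda\in\R$, the sequence $\exp(\lambda V_N-\lambda^2(\alpha_N+A_N))$ is then a martingale with mean one. We denote it by $\EE_N$ when $\lambda=1$. Using also $\lambda=2$, we get
\begin{equation}\label{mart}
e^{V_N-\alpha_N}=\EE_Ne^{A_N},\qquad\E\big[\EE_N^2\ind_{\{A_N\le t\}}\big]\le e^{2(\alpha_N+t)} .
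\end{equation}

\begin{lemma}\label{LEM:inc}
For $L\le N\le3L$, we have $\|M_N-M_L\|_{L^2(\mu)}+\|A_N-A_L\|_{L^2(\mu)}\les L^{-1/6}$.
\end{lemma}

\begin{proof}
The variance of $M_N-M_L$ is $4\sum_{L<j\le N}c_0(n_j)^2\les L^{-1/3}$.

Each $b_j$ is a sum of terms $\frac1{2\pi}u_au_{n_j-a}$, and the two factors are never paired with each other in Wick's theorem. Thus the diagrams for $\operatorname{Cov}(|b_i|^2,|b_j|^2)$ are pairs of $2$-cycles, which force $i=j$, or $4$-cycles. The $4$-cycles have weights
\[
c_0(a)^2c_0(a\pm n_i)c_0(a\pm n_j)\qquad\text{or}\qquad c_0(a)c_0(a+n_i\pm n_j)\,c_0(a+n_i)c_0(a\pm n_j).
\]
The second type reduces to the first if we apply $2xy\le x^2+y^2$ to its first two factors and shift $a$. Summing over $L<i,j\le N$ with \eqref{sums}, we obtain
\[
\operatorname{Var}(A_N-A_L)\les L^{-4/3}\Big(L\cdot L^{-2/3}+L^{2/3}\sum_ac_0(a)^2\Big)\les L^{-2/3}.\qedhere
\]
\end{proof}

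We introduce the events
\begin{gather*}
\B_j=\Big\{\max_{j/2\le i\le j}\big(|M_j-M_i|+|A_{j+1}-A_i|\big)>j^{-1/7}\Big\}\in\F_j,\\
\G_{L,N}=\bigcap_{L<j\le N}\B_j^c,\qquad \mathcal C_L=\B_L^c\cap\{A_L\le L^{1/100}\}.
\end{gather*}
By Lemma \ref{LEM:inc} and \eqref{hyp},
\begin{equation}\label{bad}
\mu(\B_j)\les e^{-j^{1/90}},\qquad\mu(\mathcal C_L^c)\les e^{-L^{1/300}} .
\end{equation}
Telescoping along $L,2L,4L,\dots,N$, we find a constant $C_0\ge1$ such that, for $N>L$,
\begin{equation}\label{good}
|M_N-M_L|+|A_N-A_L|+|A_{N+1}-A_L|\le\eps_L:=C_0L^{-1/7}\quad\text{on }\G_{L,N}.
\end{equation}

\begin{proposition}\label{PROP:comp}
Let $N\ge L$, and let $0\le f\le1$ be $\F_L$-measurable. Then, with $C$ independent of $K$,
\begin{align}
\nu_N^K(f)&\le e^{\eps_L}\nu_L^{K+\eps_L}(f)+C\sum_{L<j\le N}\nu_j^{K+\eps_j}(\B_j),\label{U}\\
\nu_N^K(1)&\ge e^{-\eps_L}\nu_L^{K-\eps_L}(\mathcal C_L)-Ce^{-L^{1/100}}.\label{L}
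\end{align}
\end{proposition}

\begin{proof}
Decompose according to the last index at which $\B_j$ occurs. This partitions the space into $\G_{L,N}$ and the events $\B_j\cap\G_{j,N}$, $L<j\le N$. On $\G_{j,N}$, \eqref{good} gives
\[
\ind_{\{M_N\le K\}}e^{V_N-\alpha_N}\le\ind_{\{M_j\le K+\eps_j\}}\,\EE_N\,e^{A_j+\eps_j}.
\]
We drop the indicator of $\G_{j,N}$ and condition on $\F_j$. This proves \eqref{U}.

Restricting instead to $\mathcal C_L\cap\G_{L,N}$, we obtain in the same way
\[
\nu_N^K(1)\ge e^{-\eps_L}\nu_L^{K-\eps_L}(\mathcal C_L)-e^{L^{1/100}}\,\E\big[\EE_N\ind_{\mathcal C_L\setminus\G_{L,N}}\big].
\]
We split the last expectation according to the first index $j>L$ at which $\B_j$ occurs. On $\mathcal C_L\cap\G_{L,j-1}$ we have $A_j\le L^{1/100}+C_0$. By the Cauchy--Schwarz inequality and \eqref{mart}, the expectation equals
\[
\sum_{L<j\le N}\E\big[\EE_j\ind_{\mathcal C_L\cap\G_{L,j-1}\cap\B_j}\big]\les e^{L^{1/100}}\sum_{j>L}e^{\alpha_j}\mu(\B_j)^{1/2}.
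\]
Since $\alpha_j\les\log j$, \eqref{L} follows from \eqref{bad}.
\end{proof}

\section{Supercritical case}\label{SEC:super}

In this section, we show that $Z_N\to\infty$ whenever $(\s,K)$ is not admissible.

\begin{proof}[Proof of Theorem \ref{THM:1} \textup{(i)}, and of \textup{(iii)} for $K>K_0$]
By the symmetry $u\mapsto-u$, we may assume $\s>0$. Fix $\delta>0$, with $K-3\delta>K_0$ if $\s^2=12$. Let $m$ be a large integer and $L=2^m$.

We first place a lump on the torus. Let $\chi$ be smooth, equal to one on the unit disc, and supported in the disc of radius two. Set
\[
p(z)=\partial_x\Big(\chi(z/m)\,\frac{12x}{3+|z|^2}\Big).
\]
Then $p=Q$ for $|z|\le m$, and $p$, $\partial_xp$ and $\partial_x^{-1}\partial_yp$ are $O(|z|^{-2})$. The function $m^2p(mx,m^2y)$ is supported in $[-2,2]^2$ and has mean zero in $x$. We view it on $\T^2$ and let $q$ be its image under $P_L$. The projection changes it by $O(m^CL^{-1/3})$ in the norm $\|\cdot\|_m$. Hence
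\[
\|q\|_m^2=48\pi m^3+O(m),\qquad\int q^3=48\pi m^3+O(m),\qquad\|q\|_{L^2}^2\sim m .
\]

Let $g$ have law $\mu_{m,L}$. By \eqref{sums}, $-\E M_L(g)\sim m$. We may therefore choose $\tau\sim1$ such that $h=\tau q/\sqrt{12}$ satisfies $\E M_L(h+g)=K-2\delta$. The variance of $M_L(h+g)$ is $\les\sum c_m^2+m^{-2}\|h\|_{L^2}^2\les m^{-1}$. By \eqref{dual} and \eqref{Wick}, $\jb{h,g}_m$ and $V_L(h+g)-V_L(h)$ are $O(m^{3/2})$ in $L^2$. So, with probability at least $\frac12$, the field $u=h+g$ belongs to the event
\[
E=\big\{|M_L(u)-K+2\delta|\le\delta,\quad|\jb{h,u-h}_m|+|V_L(u)-V_L(h)|\le m^{7/4}\big\}.
\]
By \eqref{tilt}, the Cameron--Martin formula, Lemma \ref{LEM:det} and $\alpha_L\les m$,
\begin{align*}
\log\nu_L^{K-\eps_L}(E)&\ge\log D_L(m)+\frac{K-3\delta}2m^2+V_L(h)-\frac12\|h\|_m^2-Cm^{7/4}\\
&\ge\frac{2\pi}3\Big[(1-\tau)^2(1+2\tau)+2\Big(\frac\s{\sqrt{12}}-1\Big)\tau^3\Big]m^3+\frac{K-3\delta-K_0}2m^2-Cm^{7/4}.
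\end{align*}
In both cases under consideration, this tends to infinity with $m$. Since $V_L\les m^3$ on $E$, \eqref{bad} gives $\nu_L^{K-\eps_L}(E\setminus\mathcal C_L)\to0$. Now \eqref{L} shows that $\inf_{N\ge2^m}Z_N\to\infty$.
\end{proof}

\section{Subcritical and critical cases}

From now on, $(\s,K)$ is admissible. We treat all such pairs together, at the precision needed for $\s^2=12$ and $K=K_0$.

\subsection{Coarse graining of the Gaussian fluctuations}
Let $g$ be a standard Gaussian vector in a Euclidean space. We recall two inequalities (see \cite{Led}).
\begin{itemize}
\item (Isoperimetry) If $\mathbb P(g\in\mathcal A)\ge\frac12$, then $\dist(g,\mathcal A)$ is stochastically dominated by the modulus of a standard real Gaussian.
\item (Sudakov) If $x_1,\dots,x_n$ are $\ell$-separated, then $\ell\sqrt{\log n}\les\E\max_i\jb{g,x_i}$.
\end{itemize}
For a symmetric trilinear form $T$, we write $T(v,w)$ for the vector $T(v,w,\cdot)$ and $T(v)$ for the operator $T(v,\cdot,\cdot)$. By Banach's theorem \cite{Ban}, the norm of $T$ equals $\sup_{|h|=1}|T(h,h,h)|$. Set
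\[
\mathcal R_{h_0}(v)=|T(v,v,v)|+|T(v,v)|+r\|T(v)\|+|T(h_0,v,v)| .
\]

\begin{lemma}\label{LEM:tail}
Let $1\le a\le r$. Suppose that $T$ has norm at most $1/r$, and that $\E\,\mathcal R_{h_0}(g)\le a$ whenever $|h_0|\le r$. Then, with a universal constant $C$,
\[
\mathbb P\big(T(g,g,g)\ge r^2\big)\le\exp\big(-\tfrac12r^2+Ca^{3/2}r^{1/2}\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Typical sets.}
For $|h_0|\le r$, let $e$ be a unit vector parallel to $T(h_0,h_0)$, chosen arbitrarily if this vector is zero. Write $g=\zeta e+g'$ with $g'\perp e$. Expanding gives $\mathcal R_{h_0}(g')\le C(1+|\zeta|)^3(1+\mathcal R_{h_0}(g))$. Hence, for a universal $C_1$, the vector $g'$ lies with probability at least $\frac12$ in
\[
\mathcal A_{h_0}=\{v\perp e:\mathcal R_{h_0}(v)\le C_1a\}.
\]
By isoperimetry in $e^\perp$, the variable $\dist(g,\mathcal A_{h_0})^2=\zeta^2+\dist(g',\mathcal A_{h_0})^2$ is dominated by a $\chi^2$ variable with two degrees of freedom. Thus
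\begin{equation}\label{iso}
\mathbb P\big(\dist(g,\mathcal A_{h_0})>s\big)\le e^{-s^2/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Approximate solitons.}
Let $\mathcal K=\{h:|h|\le r,\ T(h,h,h)\ge r^2-7C_1ar\}$. For $h\in\mathcal K$, we have $|T(h,h)|\le r$, and so
\begin{equation}\label{fix}
|T(h,h)-h|^2\le2r^2-2T(h,h,h)\le14C_1ar=:\ell_0^2 .
\end{equation}
Suppose that $T(g,g,g)\ge r^2$ and that $g=v+h$ with $v\in\mathcal A_{h_0}$ and $|h|\le r$. Expanding, we find that $h\in\mathcal K$ and $|T(g,g)-T(h,h)|\le3C_1a$. In particular,
\begin{equation}\label{est}
h\in\mathcal K\qquad\text{and}\qquad|h-T(g,g)|\le C\sqrt{ar}.
\end{equation}

\smallskip\noindent\textbf{Step 3: Covering.}
Let $\ell\ge8\ell_0$ and $h_0\in\mathcal K$. Consider an $\ell/2$-separated subset of $\mathcal K\cap B(h_0,\ell)$. By \eqref{fix}, the vectors $T(h,h)$ are $\ell/4$-separated as $h$ runs over this subset. On the other hand,
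\[
\E\max_h\jb{g,T(h,h)}=\E\max_hT(g,h-h_0,h+h_0)\le2r\ell\,\E\|T(g)\|\le2a\ell .
\]
By Sudakov's inequality, the subset has at most $e^{Ca^2}$ points. We start with $\ell=2r$ and halve the radius repeatedly. This gives an $8\ell_0$-net $\Lambda\subset\mathcal K$ with
\[
\log(|\Lambda|+1)\les a^2\log(2r/a)\les a^{3/2}r^{1/2}.
\]

\smallskip\noindent\textbf{Step 4: Conclusion.}
Let $s\le r$. Suppose that $T(g,g,g)\ge r^2$ and that $\dist(g,\mathcal A_{h_0})\le s$ for every $h_0\in\Lambda\cup\{0\}$. By \eqref{est} for $\mathcal A_0$, some $h_0\in\Lambda$ lies within $C\sqrt{ar}$ of $T(g,g)$. For this $h_0$, write $g=v+h$ with $v\in\mathcal A_{h_0}$ and $|h|\le s$. By \eqref{est} again, $|h-h_0|\les\sqrt{ar}$. Since $T(h_0,h_0,v)=0$,
\begin{align*}
T(g,g,g)&=T(h,h,h)+3T(h-h_0,h+h_0,v)+3T(h-h_0,v,v)+3T(h_0,v,v)+T(v,v,v)\\
&\le s^2+C_2a^{3/2}r^{1/2}.
\end{align*}
This is a contradiction for $s^2=r^2-2C_2a^{3/2}r^{1/2}$. If that number is negative, the lemma is trivial. Otherwise it follows from \eqref{iso} and a union bound over $\Lambda\cup\{0\}$.
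\end{proof}

\subsection{Tail of the interaction}

\begin{proposition}\label{PROP:tail}
Let $b,\delta>0$. There are $C,c>0$ such that, for all $N\ge1$ and $t\ge N^\delta$,
\[
\E\big[e^{V_N}\ind_{\{V_N\ge t,\ M_N\le K+bN^{-1/8}\}}\big]\le Ce^{-ct^{1/3}} .
\]
\end{proposition}

\begin{proof}
If $t$ is bounded, then so is $N$, and $V_N$ is bounded under the cutoff. We may thus assume that $t$ is large. Define $m$ and $r$ by
\[
3t=r^2=48\pi(m^3+m)/\s^2 .
\]
We apply Lemma \ref{LEM:tail} to $T(v_1,v_2,v_3)=\s\int v_1v_2v_3$ on the range of $P_N$, with the norm $\|\cdot\|_m$ and with $a=Cm^{1/10}$. By Proposition \ref{PROP:GN}, $T$ has norm at most $1/r$. If $\|h_0\|_m\le r$, then $\|h_0\|_{L^2}^2\les m$. So \eqref{Wick} bounds the means of the first, second and fourth terms of $\mathcal R_{h_0}(g)$ by $C\sqrt{\log m}$.

For the third term, write $g=g_0+\sum_Rg_R$, where $R=m,2m,4m,\dots$. Here $g_0$ has frequencies $\jb n\le2m$, and $g_R$ has frequencies $2R<\jb n\le4R$. By \eqref{sums}, $\E\|g_0\|_{L^{30}}\les m^{1/2}$ and $\E\|g_R\|_{L^{30}}\les R^{1/2}$. Let $\|h\|_m\le1$, and split $h=h_\le+h_>$ at $\jb n=R$. Then $\int g_Rh^2=\int g_Rh_>(h+h_\le)$. H\"older's inequality and \eqref{Sob} with $q=60/29$ give
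\[
\E\|T(g)\|\les\sum_RR^{1/2}(Rm)^{-19/20}\les m^{-7/5}\sim r^{-1}m^{1/10}.
\]
Lemma \ref{LEM:tail} therefore yields $\mu_{m,N}(V_N\ge t)\le\exp(-\frac32t+Cm^{9/10})$. By \eqref{tilt} and Lemma \ref{LEM:det},
\begin{multline*}
e^t\mu\big(V_N\ge t,\ M_N\le K+bN^{-1/8}\big)\\
\le\exp\Big(\frac{2\pi}3\Big(1-\frac{12}{\s^2}\Big)m^3+\frac{K-K_0}2m^2+\Big(\frac\pi6-\frac{8\pi}{\s^2}\Big)m+Cm^{9/10}\Big).
\end{multline*}
When $\s^2=12$, the coefficient of $m$ is $-\pi/2$. So the right-hand side is $\les e^{-m}$ for every admissible pair. We apply this with $t,t+1,t+2,\dots$ and sum.
\end{proof}

\subsection{Uniform bounds}
Let $\bar\nu_N=\nu_N^{K+N^{-1/8}}\ge\nu_N^K$.

\begin{proposition}\label{PROP:poly}
Let $p\ge1$ and $\delta>0$. Every $\F_L$-measurable polynomial $F$ of degree at most four satisfies
\[
\sup_N\|F\|_{L^p(\bar\nu_N)}\le C_{p,\delta}\,L^\delta\|F\|_{L^2(\mu)} .
\]
In particular, $\sup_N\bar\nu_N(1)<\infty$. Moreover, $\sum_j\nu_j^{K+\eps_j}(\B_j)<\infty$.
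\end{proposition}

\begin{proof}
Fix $b=1+C_0$ and $0<\theta\le\frac1{90}$. Let $E\in\F_L$ be an event with $\mu(E)\les e^{-L^\theta}$. We split according to whether $V_N\ge L^{\theta/2}$ and use Proposition \ref{PROP:tail}. This gives
\begin{equation}\label{small}
\nu_N^{K+bN^{-1/8}}(E)\les e^{L^{\theta/2}-L^\theta}+e^{-cL^{\theta/6}}\les e^{-L^{\theta/7}},\qquad N\le L .
\end{equation}
By \eqref{bad}, this applies to $E=\B_L$, which proves the last claim.

Now use \eqref{U} with the cutoff $K+N^{-1/8}$, and note that $N^{-1/8}+\eps_j\le bj^{-1/8}$ for $j\le N$. Taking $L=1$ and $f=1$, we get $\sup_N\bar\nu_N(1)<\infty$, since $V_1=0$. Taking $f=\ind_E$, and using \eqref{small} directly when $N\le L$, we get
\[
\sup_N\bar\nu_N(E)\les e^{-L^{\theta/8}} .
\]
Let $\|F\|_{L^2(\mu)}=1$. For $j\ge L$, the event $\{|F|>j^\delta\}$ belongs to $\F_j$. By \eqref{hyp}, its $\mu$-measure is $\les e^{-j^\theta}$ with $\theta=\min(\delta/3,1/90)$. Its $\bar\nu_N$-measure is therefore $\les e^{-j^{\theta/8}}$. Summing over $j\ge L$ gives the moment bound.
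\end{proof}

Write $\NN_L(u)=\partial_x((P_Lu)^2)$. For $L\le L'\le2L$, we have
\begin{gather*}
\E\|(P_{L'}-P_L)u\|_{\HH^{-s}}^2\les L^{(1-2s)/3},\\
\E\big|(\NN_{L'}-\NN_L)_n\big|^2\les k^2\sum_{\jb a\ges L^{1/3}}c_0(a)c_0(n-a)\les k^2L^{-1/6}.
\end{gather*}
We apply Proposition \ref{PROP:poly} to the squared norms of these differences and sum dyadically. For $s>\frac12$, $p<\infty$ and all $L'\ge L$, we obtain
\begin{equation}\label{mom}
\sup_N\|u\|_{L^p(\bar\nu_N;\HH^{-s})}<\infty,\qquad\sup_N\|\NN_{L'}-\NN_L\|_{L^p(\bar\nu_N;\HH^{-3})}\les L^{-1/13}.
\end{equation}

\subsection{Proof of the subcritical and critical cases}

\begin{proof}[Proof of Theorem \ref{THM:1} \textup{(ii)}, and of \textup{(iii)} for $K\le K_0$]
\textbf{Step 1: The edge of the cutoff.} We claim that
\begin{equation}\label{edge}
\nu_N^{K+\eps_N}(1)-\nu_N^K(1)\to0 .
\end{equation}
Let $N$ be so large that $\eps_N\le\frac12N^{-1/8}$. Freeze all modes except $\zeta=u_{n_1}$. Then $M_N=2|\zeta|^2+\text{const}$, and the density of $\zeta$ under $e^{V_N}d\mu$ is proportional to
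\[
\exp\big(-|\zeta|^2+\operatorname{Re}(\bar\zeta B+\bar\zeta^2B')\big),\qquad
B'=\frac\s\pi u_{2n_1},\quad B=2\s\big((P_Nu)^2\big)_{n_1}-2B'\bar\zeta .
\]
The coefficients $B$ and $B'$ depend only on the frozen modes. By \eqref{mom}, the event $\{|\zeta|+|B|+|B'|>R\}$ has $\bar\nu_N$-measure $O(1/R)$.

Suppose that $|B|+|B'|\le R$. On the disc $|\zeta|\le R+1$, the density then varies by at most a factor $C_R$. The set $\{\zeta:K<M_N\le K+\eps_N\}$ has area at most $\pi\eps_N/2$. If it contains a point $\zeta_0$ with $|\zeta_0|\le R$, consider the annulus $0\le|\zeta|^2-|\zeta_0|^2\le\frac14N^{-1/8}$. It has area $\frac\pi4N^{-1/8}$, and it lies in the disc and in $\{M_N\le K+N^{-1/8}\}$. Hence the left-hand side of \eqref{edge} is at most
\[
C_R\,\eps_NN^{1/8}\,\bar\nu_N(1)+C/R .
\]
Letting $N\to\infty$ and then $R\to\infty$ proves the claim.

\smallskip\noindent\textbf{Step 2: Convergence.}
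Let $0\le f\le1$ depend on finitely many modes. By \eqref{U}, Proposition \ref{PROP:poly} and \eqref{edge},
\[
\limsup_{N\to\infty}\nu_N^K(f)\le\liminf_{L\to\infty}\nu_L^K(f)<\infty .
\]
So $\nu_N^K(f)$ converges. In particular, $Z_N$ has a finite limit $Z$.

Since $\sum c_0=\infty$, we have $\mu(M_J\le K-2)>0$ for large $J$. By independence and Lemma \ref{LEM:inc}, $\liminf_L\mu(M_L\le K-1)>0$. Also $\mu(V_L<-\log L)\to0$. Hence $\nu_L^{K-\eps_L}(\mathcal C_L)\ge L^{-C}$ for large $L$, and \eqref{L} gives $Z>0$. By \eqref{mom}, the measures $\rho_N$ are tight on each $\HH^{-s}$, $s>\frac12$. Their finite-dimensional marginals converge, so they converge weakly to a probability measure $\rho$.

\smallskip\noindent\textbf{Step 3: Singularity.}
The set $O_L=\{V_L<\alpha_L/2\}$ is open. By \eqref{U},
\[
Z\rho(O_L)\le e^{\eps_L-\alpha_L/2}+C\sum_{j>L}\nu_j^{K+\eps_j}(\B_j)\to0 .
\]
By Chebyshev's inequality, $\mu(O_L)\ge1-8/\alpha_L\to1$. Hence $\rho\perp\mu$.
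\end{proof}

\section{Invariant dynamics}

\begin{proof}[Proof of Theorem \ref{THM:2}]
By weak convergence, the bounds \eqref{mom} hold for $\rho$. So $\NN_L$ converges in $L^2(\rho;\HH^{-3})$ to a limit $\NN$.

Consider the truncated equation
\[
\partial_tu=\partial_x\omega(D)u-\s P_N\NN_N(u).
\]
On the range of $P_N$, it is a Hamiltonian system that preserves Lebesgue measure, $H$ and the mass. It rotates each of the other modes. Its flow is therefore global and preserves $\rho_N$. Let $u^N$ be the solution whose initial datum has law $\rho_N$.

We may assume $s<1$. Fix $\frac12<s'<s$. We have $|k|\omega(n)\le\jb n^4$. By \eqref{mom} and stationarity, all moments of $\|u^N(t)\|_{\HH^{-s'}}$ and $\|\partial_tu^N(t)\|_{\HH^{-5}}$ are thus bounded uniformly in $N$ and $t$. By interpolation, there is $\theta>0$ such that
\[
\E\|u^N(t)-u^N(t')\|_{\HH^{-s}}^p\les_p|t-t'|^{\theta p}\qquad\text{for all }p\ge1 .
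\]
The same holds for an exponent strictly between $s'$ and $s$. By Kolmogorov's criterion, the laws of $u^N$ are tight in $C(\R;\HH^{-s})$. Let $u$ be a limit in law along a subsequence. It is stationary, and $u(t)$ has law $\rho$.

For fixed $n$ and $t$, the functional
\[
\Psi_L(u)=u_n(t)-u_n(0)-\int_0^t\big(ik\,\omega(n)u_n(t')-\s\NN_L(u(t'))_n\big)\,dt'
\]
is continuous on path space. For large $N$ we have $\Psi_N(u^N)=0$, so \eqref{mom} gives $\E|\Psi_L(u^N)|\les_{n,t}L^{-1/13}$. This bound passes to $u$. As $L\to\infty$, we obtain the integrated form of the $n$-th Fourier component of \eqref{KP}, with nonlinearity $\NN$. It holds almost surely for all $n$ and all rational $t$, and hence for all $t$ by continuity.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} S.~Albeverio, A.~B.~Cruzeiro, \emph{Global flows with invariant (Gibbs) measures for Euler and Navier--Stokes two dimensional fluids}, Comm. Math. Phys. 129 (1990).
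\bibitem{Ban} S.~Banach, \emph{\"Uber homogene Polynome in $(L^2)$}, Studia Math. 7 (1938).
\bibitem{BG} N.~Barashkov, M.~Gubinelli, \emph{The $\Phi^4_3$ measure via Girsanov's theorem}, Electron. J. Probab. 26 (2021).
\bibitem{BSS} N.~Barashkov, K.~Seong, P.~Sosoe, \emph{Sharp phase transition in the grand canonical $\Phi^3$ measure at critical chemical potential}, arXiv:2508.08427.
\bibitem{dBS} A.~de Bouard, J.-C.~Saut, \emph{Solitary waves of generalized Kadomtsev--Petviashvili equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).
\bibitem{B94} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).
\bibitem{BTT} N.~Burq, L.~Thomann, N.~Tzvetkov, \emph{Remarks on the Gibbs measures for nonlinear dispersive equations}, Ann. Fac. Sci. Toulouse Math. 27 (2018).
\bibitem{CD} S.~Chatterjee, A.~Dembo, \emph{Nonlinear large deviations}, Adv. Math. 299 (2016).
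\bibitem{Eld} R.~Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations}, Geom. Funct. Anal. 28 (2018).
\bibitem{GWP} \emph{Global well-posedness of KP-I on $\T^2$ in the energy space}, preprint, arXiv:2612.48744.
\bibitem{Gra} P.~Gravejat, \emph{Asymptotics of the solitary waves for the generalized Kadomtsev--Petviashvili equations}, Discrete Contin. Dyn. Syst. 21 (2008).
\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988).
\bibitem{Led} M.~Ledoux, \emph{Isoperimetry and Gaussian analysis}, Lecture Notes in Math. 1648, Springer, 1996.
\bibitem{LWY} Y.~Liu, J.~Wei, W.~Yang, \emph{Uniqueness of lump solution to the KP-I equation}, Proc. Lond. Math. Soc. 129 (2024); arXiv:2309.01048.
\bibitem{Nel} E.~Nelson, \emph{A quartic interaction in two dimensions}, in Mathematical Theory of Elementary Particles, MIT Press, 1966.
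\bibitem{Nik} N.~Nikov, \emph{Phase transitions for fractional $\Phi^3_d$ on the torus}, arXiv:2501.17669.
\bibitem{OOT1} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity}, arXiv:2009.03251.
\bibitem{OOT} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Stochastic quantization of the $\Phi^3_3$-model}, arXiv:2108.06777.
\bibitem{OST} T.~Oh, P.~Sosoe, L.~Tolomeo, \emph{Optimal integrability threshold for Gibbs measures associated with focusing NLS on the torus}, Invent. Math. 227 (2022).
\bibitem{Zh} Y.~Zhang, \emph{Local well-posedness of KP-I initial value problem on torus in the Besov space}, Comm. Partial Differential Equations 41 (2016).
\end{thebibliography}
\end{document}
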